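# A class equation without semisimplicity: tensor categories of prime dimension and Hopf algebras of dimension 4p

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a class equation for integral finite tensor categories in characteristic zero, using the adjoint representation twisted by the square of the antipode. We deduce that every finite tensor category of prime Frobenius–Perron dimension is a pointed fusion category. A relative version shows that a semisimple Hopf subalgebra of prime index in a non-semisimple Hopf algebra is its coradical. We also complete the classification of Hopf algebras of dimension $4p$.

## 1. Introduction

The field $k$ is algebraically closed of characteristic zero. Hopf algebras, modules and comodules are finite-dimensional.

### Previously known results

Hopf algebras of prime dimension are group algebras, by work of Kac and Zhu [Z]. Fusion categories of prime Frobenius–Perron dimension are pointed [ENO1]. Zhu's reduction to the semisimple case uses the trace of $S^2$ on the Hopf algebra, and so depends on a fiber functor. For quasi-Hopf algebras not assumed semisimple, Etingof [E] obtained partial results covering small primes. To my knowledge the general case has remained open.

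Ng completed the classification of Hopf algebras in dimensions $p^2$ and $2p$ [Ng1, Ng2]. The recent preprint [PQ] proves that Hopf algebras of dimension $pq$ are semisimple for all distinct odd primes $p,q$.

In dimension $4p$, the pointed and the semisimple Hopf algebras are known [AN, ENO2]. The full classification was known for $p=3$ [Na] and $p=5,7,11$ [CN]; see the survey [BG].

### New results

**Theorem A.** *A finite tensor category over $k$ of prime Frobenius–Perron dimension $p$ is equivalent to $\mathrm{Vec}^{\omega}_{\mathbb Z/p}$ for some 3-cocycle $\omega$. In particular, every quasi-Hopf algebra of prime dimension is semisimple.*

**Theorem B.** *Let $A$ be a semisimple Hopf subalgebra of a Hopf algebra $K$, with $\dim K/\dim A$ prime. Then $K$ is semisimple or $A$ is the coradical of $K$.*

Theorem B places no restriction on $\dim A$. The non-semisimple parts of the classifications in dimensions $p^2$, $2p$ and $pq$ follow from the case where $\dim A$ is prime (Remark 8). Our proofs do not use [PQ], and we claim no priority for that case.

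**Theorem C.** *Let $p$ be an odd prime and $H$ a non-semisimple Hopf algebra of dimension $4p$. Then $H$ or $H^*$ is pointed.*

By the list in [AN], there are therefore exactly five non-semisimple Hopf algebras of dimension $4p$: four pointed ones, and the dual of the one that is not coradically graded. The first new dimensions are $52$, $68$, $76$ and $92$.

### The idea

Femić [F], following Van Oystaeyen and Zhang [VZ], twists the adjoint action of a Hopf algebra $H$ by an automorphism $\alpha$. The resulting object $H_\alpha$ is a twisted Yetter–Drinfeld module, and its endomorphism algebra defines a class in the quantum Brauer group. Femić's point is that the construction is categorical, so it can be lifted from $H$ to the braided factor of a Radford biproduct.

We use the twisting idea, although no theorem of [F] is needed. First we take $\alpha=S^2$, which makes sense in any tensor category as the double dual. The Grothendieck ring acts on this twisted object without any pivotal structure, and this gives the class equation (§2). We then extend the argument from a Hopf algebra to a Hopf algebra relative to a semisimple subalgebra (§4). For a biproduct, this replaces its dimension by the dimension of the braided factor.

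### Standard facts

Let $\mathcal C$ be a finite tensor category with Grothendieck ring $\mathrm{Gr}$. Write $d=\mathrm{FPdim}$, and let $P(V)$ be the projective cover of a simple object $V$. Put
$$R=\sum_{V\text{ simple}} d(V)[P(V)],\qquad N=d(R)=\mathrm{FPdim}\,\mathcal C .$$
We use the following facts from [EGNO, Chapters 4 and 6].

- The tensor product of a projective object with any object is projective.
- Projective objects are injective. The socle of $P(V)$ is simple, of dimension $d(V)$.
- $yR=Ry=d(y)R$ for all $y\in\mathrm{Gr}$.
- $\mathrm{Ext}^1(\mathbf 1,\mathbf 1)=0$.

The second fact gives $[P(W):V]=[P(V):\operatorname{soc}P(W)]$, and hence
$$R=\sum_V d(P(V))\,[V]. \tag{1}$$

For a Hopf algebra $K$, with group of grouplikes $G(K)$, we use the following.

**(H1)** [NZ] If $A\subset K$ is a Hopf subalgebra, every relative $(K,A)$-Hopf module is free over $A$. In particular, $K$ is free over $A$.

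**(H2)** [LR] $K$ is semisimple if and only if it is cosemisimple, if and only if $S^2=\mathrm{id}$.

**(H3)** [R] $S^4$ is the composite of the commuting inner and co-inner automorphisms given by the distinguished grouplikes of $K$ and $K^*$. If $\Lambda\in K$ is a left integral and $\lambda\in K^*$ is a right integral with $\lambda(\Lambda)=1$, then $\operatorname{tr}F=\lambda(S(\Lambda_2)F(\Lambda_1))$ for every linear map $F:K\to K$. If $K$ is unimodular, then $S(\Lambda)=\Lambda$ and $\lambda(uv)=\lambda(S^2(v)u)$.

**(H4)** [Sch] If $A\subset K$ is a Hopf subalgebra, then $K\cong A\otimes K/KA^+$ as right $A$-modules and right $K/KA^+$-comodules.

**(H5)** [Z, Ma, Ng2] A Hopf algebra of dimension $2$, $4$, $p$ or $2p$ is a group algebra, the dual of one, or Sweedler's four-dimensional algebra. Each has a nontrivial grouplike.

**(H6)** [CN] A non-semisimple Hopf algebra of dimension $4p$, with $p$ an odd prime, is pointed if it has more than two grouplikes.

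## 2. The class equation

In this section $\mathcal C$ is strict and integral, meaning that $d$ takes integer values.

**Theorem 1.** *There is a faithful right $\mathrm{Gr}\otimes k$-module $U$ such that $\dim U=N$ and $\operatorname{tr}(y\,|\,U)\in N\mathbb Z$ for all $y\in\mathrm{Gr}$.*

For $Y\in\mathcal C$ define two vector spaces, with $X$ running over the projective objects:
$$W(Y)=\bigoplus_X\mathrm{Hom}(X,Y\otimes X)\Big/\!\sim,\qquad W'(Y)=\bigoplus_X\mathrm{Hom}(X\otimes Y,X)\Big/\!\sim .$$
The relations are
$$fu\sim(Y\otimes u)f,\qquad g(u\otimes Y)\sim ug$$
for $u:X\to X'$, $f:X'\to Y\otimes X$ and $g:X'\otimes Y\to X$.

If $X$ is a direct sum, the class of a matrix is the sum of the classes of its diagonal entries. Thus indecomposable $X$ suffice, and both spaces are finite-dimensional.

For $\mathcal C=\mathrm{Rep}\,H$ one finds $W(Y)=H\otimes_HY$, where $H$ has the right action $h\triangleleft c=S(c_2)hc_1$. The untwisted adjoint action has $S^{-1}$ in place of $S$. Up to left–right conventions, this is the module $H_{S^2}$ of [F].

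An object $V$ acts on the two spaces by
$$[f]\cdot V=[f\otimes V],\qquad V\cdot[g]=[V\otimes g].$$
An exact sequence $0\to V'\to V\to V''\to0$ splits after tensoring with a projective $X$. With respect to such a splitting, $f\otimes V$ is triangular with diagonal entries $f\otimes V'$ and $f\otimes V''$. So $W(Y)$ is a right $\mathrm{Gr}$-module. Likewise $W'(Y)$ is a left $\mathrm{Gr}$-module.

The next lemma is a version of the reciprocity for traces of commuting functors [Po, BN]. Projectivity of $P$ replaces the usual smoothness hypothesis.

**Lemma 2.** *Let $P$ be projective and $V$ arbitrary. Then*
$$\operatorname{tr}(V\,|\,W(P))=\operatorname{tr}(P\,|\,W'(V)).$$
*Moreover, $\dim W(P)$ is the trace of left multiplication by $[P]$ on $\mathrm{Gr}$.*

*Proof.* Put $F=P\otimes-$ and $G=-\otimes V$. We first describe $F$ (compare [MM]).

Identify $\mathcal C$, as an abelian category, with the modules over a finite-dimensional algebra $E$. Since $F$ is exact, $F=M\otimes_E-$ for a bimodule $M$ that is projective on the right. For simple modules $L,L'$,
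$$\mathrm{Ext}^1_{E\otimes E^{op}}(M,\mathrm{Hom}_k(L,L'))\cong\mathrm{Ext}^1_E(FL,L')=0,$$
because $FL$ is projective. Every simple bimodule has the form $\mathrm{Hom}_k(L,L')$, so $M$ is a projective bimodule. Hence
$$F\cong\bigoplus_a Q_a\otimes_k\mathrm{Hom}(Q'_a,-)$$
for finitely many projective objects $Q_a,Q'_a$.

A morphism $X\to FX$ is now a sum of tensors $u\otimes v$, with $u:X\to Q_a$ and $v:Q'_a\to X$. The map $[u\otimes v]\mapsto uv$ is an isomorphism
$$W(P)\cong\bigoplus_a\mathrm{Hom}(Q'_a,Q_a), \tag{2}$$
with inverse $u\mapsto[u\otimes\mathrm{id}]$. Therefore
$$\dim W(P)=\sum_a\sum_{L\text{ simple}}\dim\mathrm{Hom}(Q'_a,L)\,[Q_a:L]=\sum_L[P\otimes L:L].$$
This proves the second assertion.

The equality $GF=FG$ becomes a natural isomorphism $\theta$ between the corresponding direct sums. By Yoneda's lemma, its component from summand $a$ to summand $b$ is given by a tensor
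$$\theta_{ba}=\sum s\otimes t\in\mathrm{Hom}(GQ_a,Q_b)\otimes\mathrm{Hom}(Q'_b,GQ'_a).$$
On $GQ_a\otimes v$, this component is $\sum s\otimes G(v)t$.

Under (2), $V$ acts by $u\mapsto\sum s\,G(u)\,t$. Thus
$$\operatorname{tr}(V\,|\,W(P))=\sum_a\sum_{\theta_{aa}}\operatorname{tr}\big(u\mapsto s\,G(u)\,t\ \big|\ \mathrm{Hom}(Q'_a,Q_a)\big), \tag{3}$$
where the inner sum runs over the terms $s\otimes t$ of $\theta_{aa}$.

For $t:Q'_a\to GQ'_a$ and $g:GX\to X$, put
$$\mu_t(g)=\operatorname{tr}\big(v\mapsto g\,G(v)\,t\ \big|\ \mathrm{Hom}(Q'_a,X)\big).$$
By cyclicity of the trace, $\mu_t$ is a well-defined functional on $W'(V)$. The object $P$ sends $[g]$ to $[F(g)\theta_X]$. Taking diagonal entries gives
$$P\cdot[g]=\sum_a\sum_{\theta_{aa}}\mu_t(g)\,[s].$$
This operator has trace $\sum_a\sum_{\theta_{aa}}\mu_t(s)$, which is the right side of (3). ∎

*Proof of Theorem 1.* Put $U=\bigoplus_{L\text{ simple}}W(P(L))^{\oplus d(L)}$. By Lemma 2, $\dim U$ is the trace of $y\mapsto Ry=d(y)R$, which is $N$. Also
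$$\operatorname{tr}(V\,|\,U)=\operatorname{tr}(R\,|\,W'(V))\in N\mathbb Z,$$
because $R/N$ is an idempotent.

For faithfulness, note that $W(P(\mathbf 1))$ maps onto $W(\mathbf 1)$ equivariantly. Let $\mu$ be the functional on $W(\mathbf 1)$ sending the class of $f:X\to X$ to the trace of $f$ on $\mathrm{Hom}(X,\mathbf 1)$. Then
$$\mu([\mathrm{id}_{P(L)}]\cdot V)=\dim\mathrm{Hom}(P(L)\otimes V,\mathbf 1)=[V^*:L].$$
As $L$ varies, these functionals separate the elements of $\mathrm{Gr}\otimes k$. ∎

## 3. Prime dimension

We play a congruence against a positivity statement.

**Lemma 3.** *Let $p$ be a prime, and let $\mathfrak p$ be a prime above $p$ in the integral closure of $\mathbb Z_{(p)}$ in $k$. Let $T$ be an operator whose eigenvalues are integral over $\mathbb Z_{(p)}$. Suppose that $\operatorname{tr}T^j\in p\mathbb Z_{(p)}$ for all $j\ge0$. Then the number of eigenvalues in each residue class modulo $\mathfrak p$, counted with multiplicity, is divisible by $p$.*

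*Proof.* Let $n_c$ be the number of eigenvalues with residue $c$. Then $\sum_c n_cc^j=0$ in the residue field for all $j\geq 0$. By the Vandermonde determinant, every $n_c$ is zero in that field. ∎

**Lemma 4.** *Let $B$ be a $\mathbb Q$-algebra with a basis $b_0=1,b_1,\dots,b_r$ whose structure constants are nonnegative. Let $d:B\to\mathbb Q$ be an algebra homomorphism with all $d(b_i)>0$. Write $L_b$ for left multiplication by $b$, and put*
$$\delta(b)=(r+1)\,d(b)-\operatorname{tr}(L_b\,|\,B).$$
*Then $\delta(b_0)=0$ and $\delta(b_i)>0$ for $i\ge1$. If $\rho b=d(b)\rho$ for all $b\in B$, then $\delta(\rho)=r\,d(\rho)$.*

*Proof.* Applying $d$ shows that the coefficient of $b_j$ in $b_ib_j$ is at most $d(b_i)$. For $j=0$ and $i\ge1$ this coefficient is zero. Finally, $L_\rho$ has trace $d(\rho)$. ∎

*Proof of Theorem A.* Let $V_0=\mathbf 1,V_1,\dots,V_r$ be the simple objects. Put $d_i=d(V_i)$ and $c_{ij}=[P(V_i):V_j]$. Then $p=\sum c_{ij}d_id_j$ and $c_{ii}\ge1$.

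We first check that $\mathcal C$ is integral. For $p=2$, the inequality $\sum d_i^2\le2$ forces all $d_i=1$.

Let $p$ be odd, and let $\chi:\mathrm{Gr}\to\mathbb C$ be a Galois conjugate of $d$. Then $|\chi(V_i)|\le d_i$ and $p=\sum c_{ij}\chi(V_i)\chi(V_j)$, so $\chi(V_i)=\pm d_i$. Extend $\chi$ linearly over $\mathbb R$. If $\chi\ne d$, the identity $yR=d(y)R$ gives $\chi(R)=0$. Then
$$p=d(R)+\chi(R)=\sum c_{ij}d_i\,(d_j+\chi(V_j))$$
is twice an algebraic integer, which is impossible. So every $d_i$ is rational, and hence an integer.

Now apply Theorem 1. Since $\dim U=p$, Lemma 3 shows that all eigenvalues of $[V_i]$ on $U$ are congruent modulo $\mathfrak p$. Since $U$ is faithful, the set of these eigenvalues is the set of eigenvalues of $L_{[V_i]}$ on $\mathrm{Gr}\otimes k$. It contains $d_i$.

Apply Lemma 4 to $B=\mathrm{Gr}\otimes\mathbb Q$. By the congruence just proved, the integer $\delta(V_i)$ is divisible by $p$. It is positive for $i\ge1$. Equation (1) gives
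$$\sum_{i=1}^r d(P(V_i))\,\delta(V_i)=\delta(R)=rp .$$
Each of the $r$ terms is at least $p$. Hence $d(P(V_i))=1$ for all $i\geq1$, so these $V_i$ are invertible and projective.

We have $r\ge1$, since otherwise $\mathrm{Ext}^1(\mathbf 1,\mathbf 1)=0$ would give $\mathcal C=\mathrm{Vec}$. Thus $\mathbf 1\cong V_1\otimes V_1^*$ is projective. So $\mathcal C$ is semisimple with $p$ simple objects, all invertible. ∎

## 4. Prime index

Let $K$ be a Hopf algebra of dimension $N$, and put $H=K^*$. Identify right $K$-comodules with left $H$-modules. The characters $\chi_V\in K$ embed $\mathrm{Gr}$ in $K$, with $d=\varepsilon$ and $R=\chi_K$.

Here the class equation can be read directly on $K$:
$$\operatorname{tr}(L_{\chi_V}\,|\,K)\in N\mathbb Z. \tag{4}$$
Indeed, let $\eta\in H$ be the character of the regular $K$-module. Then $\eta^2=N\eta$, and the left side of (4) is the trace of $\eta$ on $V$.

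Let $A\subset K$ be a semisimple Hopf subalgebra. Put $m=\dim A$ and $n=N/m$. For now $n$ is arbitrary. The element $e=\chi_A/m$ is the idempotent integral of $A$, and $\dim eK=n$ by (H1).

**Lemma 5.** *The coradical $K_0$ satisfies $AK_0A\subset K_0$.*

*Proof.* This is Linchenko's argument [Li]. The algebra $H$ is an $A$-module algebra via $(a\cdot h)(c)=h(ca)$. Let $\tau(h)=\operatorname{tr}(L_h\,|\,H)$. We have $L_{a\cdot h}=a_1\circ L_h\circ S(a_2)$, and $S^2=\mathrm{id}$ on $A$. Hence $\tau(a\cdot h)=\varepsilon(a)\tau(h)$.

In characteristic zero, the Jacobson radical of $H$ is $J=\{j:\tau(jH)=0\}$. The identity $(a\cdot j)h=a_1\cdot\big(j\,(S(a_2)\cdot h)\big)$ shows that $J$ is $A$-stable. Since $K_0=J^\perp$, we get $K_0A\subset K_0$. Applying $S$ gives the other side. ∎

For simple comodules, write $V\sim V'$ if $V'$ occurs in $A\otimes V\otimes A$. That comodule is semisimple by Lemma 5, so adjunction shows that $\sim$ is an equivalence relation. Its classes are the double cosets $D_0,\dots,D_r$, where $D_0$ consists of the simple $A$-comodules. (For semisimple $K$, see [Bu].)

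Let $C_i$ be the sum of the simple subcoalgebras belonging to $D_i$. Then $AC_iA\subset C_i$. Put
$$b_i=\frac{\chi_{C_i}}m=\frac1m\sum_{V\in D_i}(\dim V)\,\chi_V .$$
The next lemma shows that the denominators do not accumulate in products.

**Lemma 6.** *Let $M$ be a relative Hopf module, with left $A$-action and right $K$-coaction. Then $b_i\chi_M=\chi_{C_i\otimes_AM}$.*

*Proof.* The isomorphism in (H4) has the form $c\mapsto\gamma(c_1)\otimes\overline{c_2}$ for a linear map $\gamma:K\to A$. For any left $A$-module $Y$, define
$$\Phi_Y:K\otimes Y\to A\otimes(K\otimes_AY),\qquad c\otimes y\mapsto\gamma(c_1)\otimes(c_2\otimes y).$$
This is natural in $Y$. If $Y$ is a relative Hopf module, then $\Phi_Y$ is $K$-colinear, with trivial coaction on the factor $A$.

The map $\Phi_K$ is a morphism of right $K$-Hopf modules, with $K$ acting on the last factor. Its reduction modulo $K^+$ is the isomorphism in (H4). By the fundamental theorem of Hopf modules, $\Phi_K$ is bijective. Every $A$-module is a direct summand of a sum of copies of $K$, so every $\Phi_Y$ is bijective.

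Thus $\Phi_M$ restricts to a colinear injection $C_i\otimes M\to A\otimes(C_i\otimes_AM)$. The two sides have the same dimension, because $C_i$ is free over $A$ by (H1). Taking characters proves the lemma. ∎

Taking $M=A$ gives $b_ie=b_i$. Since $S$ permutes the $b_i$ and fixes $e$, also $eb_i=b_i$.

On the span of $\{\chi_V:V\in D_i\}$, the projection $y\mapsto eye$ has a strictly positive matrix. It therefore has rank one, by the Perron–Frobenius theorem. So $b_0=e,b_1,\dots,b_r$ is a basis of
$$B=e(\mathrm{Gr}\otimes\mathbb Q)e,$$
and its structure constants are nonnegative.

Since $R\in B$, equation (1) gives $R/m=\sum w_ib_i$, where $w_i=\dim P(V)/\dim V\ge1$ for any $V\in D_i$. Lemma 4 yields
$$\sum_{i=1}^r w_i\,\delta(b_i)=rn. \tag{5}$$

*Proof of Theorem B.* Let $n=p$ be prime. By Lemma 6 and induction,
$$b_i^{\,j}=\frac1m\,\chi_{C_i\otimes_A\cdots\otimes_AC_i}\in\frac1m\mathrm{Gr}\qquad(j\ge1).$$
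The powers of $b_i$ lie in a lattice, so $b_i$ is integral over $\mathbb Z$. By (4), all powers of $L_{b_i}$ have trace in $p\mathbb Z$ on the $p$-dimensional space $eK$. By Lemma 3, all eigenvalues of $L_{b_i}$ on $eK$ are congruent modulo $\mathfrak p$.

The subspace $B\otimes k\subset eK$ is invariant, and contains the eigenvector $R$ with eigenvalue $d(b_i)$. Hence $\delta(b_i)$ is an integer divisible by $p$. It is positive for $i\ge1$, so (5) forces $w_i=1$ for all $i\ge1$. Thus every simple comodule outside $D_0$ is projective and injective.

It follows that $K=K'\oplus C_1\oplus\dots\oplus C_r$, where $K'$ is the largest subcoalgebra with coradical $A$. The $K'$-comodules are the comodules whose composition factors all lie in $D_0$. They are closed under tensor products and duals, so $K'$ is a Hopf subalgebra.

By (H1), $K'=K$ or $K'=A$. In the first case $K_0=A$. In the second case $K$ is cosemisimple, hence semisimple. ∎

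## 5. Dimension 4p

Here the available index is not prime. The action of $S^2$ supplies the missing divisibility by $2$ or $4$. The next lemma adapts parity arguments of Ng [Ng1, Ng2] to idempotents.

**Lemma 7.** *Let $K$ be a non-semisimple Hopf algebra whose antipode has order a power of $2$. Let $f\in K$ be an idempotent with $S^2(f)=f$.*

1. *We have $\operatorname{tr}(S^2\,|\,Kf)=0$, and $\dim Kf$ is even.*
2. *If $G(K)$ and $G(K^*)$ are trivial and $S(f)=f$, then $4$ divides $\dim Kf$.*

*Proof.* (1) By (H3), the map $c\mapsto S^2(c)f$ has trace
$$\lambda(S(\Lambda_2)S^2(\Lambda_1)f)=\varepsilon(\Lambda)\lambda(f)=0.$$
A vanishing sum of roots of unity of $2$-power order has an even number of terms.

(2) Now $S^4=\mathrm{id}$, $\lambda S=\lambda$ and $\lambda(uv)=\lambda(S^2(v)u)$. The form $\langle u,v\rangle=\lambda(S(u)v)$ is nondegenerate and $S^2$-invariant. It satisfies $\langle v,u\rangle=\langle u,S^2v\rangle$, and $Kf$ is orthogonal to $K(1-f)$.

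So the form is symplectic on the $(-1)$-eigenspace of $S^2$ in $Kf$. By (1), that eigenspace has dimension $\frac12\dim Kf$. ∎

**Remark 8.** Let $K$ be non-semisimple of dimension $pq\neq4$, with $p,q$ prime. By (H3) and Lemma 7(2) with $f=1$, either $K$ or $K^*$ has a nontrivial grouplike. By Theorem B, that Hopf algebra is pointed with a group of prime order. It then contains a Taft algebra, by the Taft–Wilson theorem. So $p=q$ and $K$ is a Taft algebra. This recovers the results of [Ng1, Ng2, PQ].

### Setup for Theorem C

Suppose that $H$ is non-semisimple of dimension $4p$, and that neither $H$ nor $K=H^*$ is pointed. These assumptions are symmetric in $H$ and $K$. By (H6), both groups of grouplikes have order at most $2$. Hence $S^8=\mathrm{id}$ by (H3).

After interchanging $H$ and $K$ if necessary, we may assume that
$$|G(K)|=2,\quad\text{or}\quad |G(K)|=|G(H)|=1. \tag{6}$$
Use the notation of §4 with $A=kG(K)$. Then $D_0$ consists of the one-dimensional $H$-modules, and $r\ge1$. If $m=2$, write $G(K)=\{\varepsilon,\alpha\}$, and call a simple module $V$ *fixed* if $\alpha\otimes V\cong V$ or $V\otimes\alpha\cong V$.

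**Lemma 9.** *For every $b\in B_{(p)}:=e(\mathrm{Gr}\otimes\mathbb Z_{(p)})e$, we have $\delta(b)\in p\mathbb Z_{(p)}$.*

*Proof.* It suffices to show that $d\bmod p$ is the only simple module of $\overline B=B_{(p)}/pB_{(p)}$. Suppose there is another.

Choose $b\in B_{(p)}$ lifting the central idempotent of $\overline B/\operatorname{rad}\overline B$ that belongs to $d$. The antipode is an anti-automorphism of $B_{(p)}$ that preserves $d$ and has order dividing $8$. By averaging, we may assume $S(b)=b$.

On $\overline B$, the operator $L_b$ has both $0$ and $1$ as eigenvalues. So its eigenvalues on $eK$ lie in at least two classes modulo $\mathfrak p$. Let $f$ be the spectral idempotent of $b\in eKe$ for one class. It is a polynomial in $b$, with $e$ as the unit, so $S(f)=f$. Moreover,
$$0<\dim Kf=\dim fK<\dim eK=4p/m.$$
By (4) and Lemma 3, $p$ divides $\dim fK$. By (6) and Lemma 7, so does $4/m$. This is a contradiction. ∎

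For $i\ge1$ and $V\in D_i$, put
$$t_i=\delta(e\chi_Ve)/p,\qquad c_i=|D_i|\,t_i\dim P(V).$$
These positive numbers do not depend on the choice of $V$. Equation (5) becomes
$$c_1+\dots+c_r=4r. \tag{7}$$

**Lemma 10.** *For $V\in D_i$ with $i\geq 1$, we have $c_i\ge\dim P(V)$. If $m=2$ and $V$ is not fixed, then $c_i\ge2\dim P(V)$.*

*Proof.* On $B$, left multiplication by $e\chi_Ve$ is the map $y\mapsto e\chi_Vy$. Its multiple by $m$ preserves the lattice $B\cap\mathrm{Gr}$. The map itself preserves this lattice if $e\chi_V=\chi_Ve$. With Lemma 9, we get $mt_i\in\mathbb Z$ in general, and $t_i\in\mathbb Z$ if $e\chi_V=\chi_Ve$.

If $|D_i|=1$, then $e\chi_V=\chi_Ve$, so $t_i\ge1$. If $|D_i|=4$, then $|D_i|t_i\ge2$. If $|D_i|=2$, then $|D_i|t_i\ge1$. In this last case, if $V$ is not fixed, then $\alpha\otimes V\cong V\otimes\alpha$, so $t_i\ge1$. ∎

A non-projective simple module has $\dim P(V)\ge2\dim V$. So (7) and Lemma 10 leave two alternatives.

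**(a)** Some $c_i<4$. Then there is a simple projective module of dimension $2$ or $3$, and it is fixed if $m=2$.

**(b)** All $c_i=4$. Then $\dim P(V)\le4$ for every simple $V$ with $\dim V\ge2$.

In case (b), all composition factors of $P(\mathbf 1)$ are one-dimensional. Indeed, suppose $V$ occurs in $P(\mathbf 1)$ with $\dim V\ge2$. Then the one-dimensional socle of $P(\mathbf 1)$ occurs in $P(V)$, so $\dim P(V)\ge2\dim V+1\ge5$.

Let $K'$ be the largest pointed subcoalgebra of $K$. It is a proper Hopf subalgebra. If all composition factors of $P(\mathbf 1)$ are one-dimensional, then $P(\mathbf 1)$ is a non-semisimple $K'$-comodule. So (H1) and (H5) give:

> (∗) If all composition factors of $P(\mathbf 1)$ are one-dimensional, then $K'$ is Sweedler's algebra, $m=2$ and $\dim P(\mathbf 1)=2$.

### Proof of Theorem C

**Step 1: $m=2$.** Suppose both groups of grouplikes are trivial. By (∗), we are in case (a). Let $V$ be the simple projective module given there.

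Since $H$ is unimodular, the last identity in (H3) shows that $S^2$ fixes the center of $H$. Apply Lemma 7(1) to $H$ and the central idempotent of $V$. It shows that $(\dim V)^2$ is even, so $\dim V=2$.

The module $P(\mathbf 1)$ is a summand of $V^*\otimes V$, so its dimension is at most $4$. Its head and socle are trivial, and $\mathrm{Ext}^1(\mathbf 1,\mathbf 1)=0$. Its composition factors are therefore $\mathbf 1,Y,\mathbf 1$, with $Y$ simple of dimension $2$.

Write $P(\mathbf 1)=Hf$ for an idempotent $f$ with $S^2(f)=f$. To obtain $f$, average a lift of the corresponding central idempotent of $H/J$, and take a suitable polynomial in the result.

The involution $S^2$ acts trivially on the head of $Hf$, which is spanned by the image of $f$. It also acts trivially on the socle, which is spanned by the integral. By Lemma 7(1), it acts as $-1$ on $Y$. Hence $S^2(h)$ and $h$ act identically on $Y$ for every $h\in H$.

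The matrix coefficients of $Y$ thus generate a nontrivial Hopf subalgebra of $K$ on which $S^2=\mathrm{id}$. It is semisimple by (H2), and hence proper. By (H5) it has a nontrivial grouplike, a contradiction.

**Step 2: Sweedler's algebra is a retract of $H$.** In case (a), the simple projective module $V$ is fixed. Its coefficient coalgebra is then free over $A$ by (H1), so $\dim V=2$. The tensor product of $V$ with a suitable dual is projective, has dimension $4$, and maps onto both $\mathbf 1$ and $\alpha$. So $\dim P(\mathbf 1)=2$.

Thus (∗) applies in both cases. The modules $P(\mathbf 1)$ and $P(\alpha)$ have composition factors $\mathbf 1$ and $\alpha$. They form a block $Hz$, where $z$ is a central idempotent. The Hopf surjection $\pi:H\to T:=(K')^*$ onto Sweedler's algebra has kernel $H(1-z)$.

Since $\operatorname{soc}P(\mathbf 1)=\alpha$, the algebra $H$ is not unimodular, and its modular character is $\alpha$. On $T$ we have $S^4=\mathrm{id}$, while the co-inner automorphism given by $\alpha$ is nontrivial. By (H3), the distinguished grouplike of $H$ is therefore nontrivial. So $|G(H)|=2$.

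Condition (6) now also holds with $H$ and $K$ interchanged. Hence $H$ contains a copy $L$ of Sweedler's algebra, with generators satisfying
$$g^2=1,\quad x^2=0,\quad gx=-xg,\quad \Delta g=g\otimes g,\quad\Delta x=x\otimes1+g\otimes x.$$
By (H1), $P(\mathbf 1)$ is projective over $L$, so $\pi(x)\ne0$. Therefore $\pi|_L:L\to T$ is an isomorphism. In particular, $\alpha(g)=-1$.

**Step 3: no simple module is projective.** Let $V$ be simple. Give $\mathrm{End}_k(V)\cong V\otimes V^*$ the adjoint action $h\triangleright F=h_1FS(h_2)$. Then
$$x\triangleright F=xF-(g\triangleright F)\,x. \tag{8}$$
Let $\mathcal E=z\triangleright\mathrm{End}_k(V)$.

The $T$-modules are closed under tensor products and duals. By adjunction, the tensor product of a $T$-module and a module killed by $z$, in either order, is killed by $z$. So $\mathcal E$ is a unital subalgebra, and $F\mapsto z\triangleright F$ is an $H$-linear $\mathcal E$-bimodule projection onto $\mathcal E$.

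Let $\xi\in\mathcal E$ be the projection of the operator $x$. Since $g\triangleright x=-x$ and $x\triangleright x=0$, we have $g\triangleright\xi=-\xi$ and $x\triangleright\xi=0$. Projecting (8) gives
$$x\triangleright F=\xi F-(g\triangleright F)\,\xi\qquad(F\in\mathcal E). \tag{9}$$
Taking $F=\xi$ yields $\xi^2=0$.

The algebra $H$ acts on $\mathcal E$ through $T=\pi(L)$, so $k\xi$ is an $H$-submodule. The identity $h\xi=(h_1\triangleright\xi)h_2$ then shows that $\xi(V)$ is a submodule of $V$. Since $V$ is simple and $\xi$ is nilpotent, $\xi=0$. By (9), $x$ acts as zero on $\mathcal E$.

If $V$ were projective, then $\mathcal E$ would be a nonzero projective $L$-module. But $x$ acts nontrivially on every such module. So $V$ is not projective.

**Step 4: $x$ lies in the radical $J$.** By Step 3 we are in case (b). Every simple $V$ with $\dim V\geq2$ therefore has $\dim V=2$ and $\dim P(V)=4$. By Lemma 10, it is fixed.

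Suppose $\alpha\otimes V\cong V$. Then there is an invertible $F\in\mathrm{End}_k(V)$ with $h\triangleright F=\alpha(h)F$ for all $h$. Thus $gF=-Fg$, and $xF+Fx=0$ by (8). In an eigenbasis for $g$,
$$F=\begin{pmatrix}0&s\\t&0\end{pmatrix},\qquad x=\begin{pmatrix}0&u\\v&0\end{pmatrix},$$
with $st\ne0$, $uv=0$ and $ut+sv=0$. Hence $u=v=0$, so $x$ kills $V$.

If instead $V\otimes\alpha\cong V$, apply this to $V^*$. It shows that $S(x)=-gx$ kills $V$, and hence so does $x$. Finally, $x$ kills the one-dimensional modules. Thus $x\in J$.

**Step 5: the contradiction.** Every $P(V)$ has length two and dimension $2\dim V$. So $J^2=0$ and $\dim H/J=2p$.

The ideal $HxH\subset J$ is a nonzero Hopf ideal. Its codimension is at least $2p$, and is a proper divisor of $4p$ by (H1). Hence $J=HxH$.

So $H/J$ is a semisimple Hopf algebra of dimension $2p$ with exactly two one-dimensional modules. By (H5), $H/J=k\Gamma$, where $\Gamma$ is dihedral of order $2p$.

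Since $J^2=0$, the space $J$ is a Hopf bimodule over $k\Gamma$, of dimension $2p$. Its right coinvariants therefore form a line, which is spanned by $x$. For $\gamma\in\Gamma$, the element $\gamma x\gamma^{-1}$ is again right coinvariant, so it is a nonzero multiple of $x$.

Under the left coaction, $x$ has degree $\bar g$, the image of $g$ in $\Gamma$, and $\gamma x\gamma^{-1}$ has degree $\gamma\bar g\gamma^{-1}$. So $\bar g$ is central in $\Gamma$. It is nontrivial, because $\alpha(g)=-1$. But a dihedral group of order $2p$ with $p$ odd has trivial center. This contradiction proves Theorem C. ∎
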